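\documentclass{article}
\usepackage{times,amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{Def}{Definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Bx}{\mathrm{Box}}

\begin{document}
\title{Weak Calibration Takes $\eps^{-d/2\pm1/2}$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hazan and Kakade asked how many rounds are needed to calibrate forecasts over $d$ outcomes. For weak calibration (Lipschitz tests, randomized forecasters) and fixed $d\ge5$, we show that the answer lies between $\eps^{-(d-1)/2+o(1)}$ and $\eps^{-(d+1)/2-o(1)}$. The upper bound is attained in polynomial time per round. We also show that strong calibration needs at least $\eps^{-(d+3)/2+o(1)}$ rounds for every $d\ge3$. In particular, three outcomes force cumulative error $T^{2/3-o(1)}$, although two do not.
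\end{abstract}

\section{Introduction}

Each evening a forecaster announces probabilities for $d$ kinds of weather. She is \emph{calibrated} if, on the days that follow a given announcement, each kind occurs about as often as she said. The \emph{strong} version of this requirement audits each announcement separately. The \emph{weak} version pools similar announcements, by auditing with Lipschitz functions of the forecast.

Foster and Vohra \cite{FV98} proved that a randomized forecaster can be strongly calibrated on every sequence, and the standard grid method reaches error $\eps$ in $O_d(\eps^{-(d+1)})$ rounds. Kakade and Foster \cite{KF08} introduced the weak version. Hazan and Kakade \cite{HK12} showed that a fast deterministic algorithm for a triangulated form of it would give $PPAD\subseteq RP$. They left open the statistical complexity of both versions, that is, the number of rounds needed when computation is free.

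Two regimes have since been studied closely. For $d=2$, the optimal cumulative weak error is $\Theta(\sqrt T)$ \cite{QZ24,JG26}. The optimal cumulative strong error is $T^{\gamma+o(1)}$ with $0.58<\gamma<0.61$ \cite{N26}, following \cite{QV21,DDF25}. When $d$ is large compared with $1/\eps$, strong calibration takes $d^{\Theta(1/\eps)}$ rounds, by the work of \cite{P25,FGMS25,FM26} and of Zou (see \cite{T26}). Those lower bounds let the dimension grow with $1/\eps$. For a fixed set of outcomes and $\eps\to0$, we know of no published lower bound with a better exponent than the binary ones.

In this regime we determine the exponent of weak calibration to within $\pm1/2$. It is about half the dimension of the simplex. Our main result, Theorem~\ref{thm:weak}, has the following consequence.

\begin{Cor}\label{cor:intro}
Fix $d\ge5$. As $\eps\to0$, the least number of rounds in which a randomized forecaster can guarantee expected weak calibration rate $\eps$ lies between
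\[
\eps^{-(d-1)/2+o(1)}\quad\text{and}\quad \eps^{-(d+1)/2-o(1)} .
\]
\end{Cor}

The lower bound needs no complexity assumption, and it holds for outcomes fixed in advance. It also applies to the distance from calibration, whose binary $\sqrt T$ rate therefore fails from six outcomes on. For strong calibration the same construction gives the larger exponent $(d+3)/2$ (Theorem~\ref{thm:strong}). So strong calibration is polynomially harder than weak calibration for every $d\ge3$.

We use several earlier ideas. Stopping early to preserve an error, and steering later outcomes away from old forecasts, come from \cite{QV21,QZ24}. Random trees of outcomes appear in \cite{DDF25,P25}, and hidden random tests in the work of Zou and of Tang \cite{T26}. The exponent $d/2$ reflects the classical count of caps of a convex body \cite{D74}. Our algorithm combines unbiased rounding, whose second-order cost was exploited in \cite{FKO25}, with chaining of gradient learners as in \cite{GG15}. The main new steps are a way to turn a hidden test by means of rare skips, and a nesting that keeps the test Lipschitz.

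\section{Calibration}

We write $\|\cdot\|$ for the $\ell_1$ norm, $\|\cdot\|_2$ for the Euclidean norm and $|\cdot|$ for the $\ell_\infty$ norm. In round $t$ the forecaster draws $p_t$ from a distribution over the probability simplex $\Delta_d$. She then sees the outcome $X_t\in\{e_1,\dots,e_d\}$. An adaptive adversary may choose $X_t$ from the past rounds, but does not see $p_t$.

A \emph{test} is a function $s:\Delta_d\to[-1,1]^d$. Its \emph{score} is $\sum_{t\le T}\ip{s(p_t)}{X_t-p_t}$.

\medskip\noindent{\bf Strong Calibration:} Here every test is allowed.

\begin{Def}
The strong calibration rate is
\[
C_T=\frac1T\sup_s\sum_{t=1}^T\ip{s(p_t)}{X_t-p_t}=\frac1T\sum_p\Big\|\sum_{t:\,p_t=p}(X_t-p)\Big\| .
\]
\end{Def}

\noindent{\bf Weak Calibration:} Call a test \emph{Lipschitz} if $|s(p)-s(q)|\le\|p-q\|$ for all $p,q$.

\begin{Def}
The weak calibration rate is
\[
W_T=\frac1T\sup_{s\ \mathrm{Lipschitz}}\ \sum_{t=1}^T\ip{s(p_t)}{X_t-p_t}.
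\]
\end{Def}

This is the quantitative form of the notion in \cite{KF08}, now often called smooth calibration error. Clearly $W_T\le C_T$. If the forecasts $q_1,\dots,q_T$ are perfectly calibrated, then $W_T\le\frac3T\sum_t\|p_t-q_t\|$. So a lower bound on $W_T$ is also one on the distance from calibration.

Given a triangulation with vertex set $V$, let $\omega_v(p)$ be the barycentric weight of the vertex $v$ in $p$. Thus $\sum_v\omega_v(p)=1$ and $\sum_v\omega_v(p)v=p$. Suppose all simplices have diameter at most $\eps$. Replacing a Lipschitz test $s$ by $\sum_v\omega_v(\cdot)s(v)$ changes it by at most $\eps$, so
\begin{equation}\label{eq:hk}
\frac1T\sum_{v\in V}\Big\|\sum_{t=1}^T\omega_v(p_t)(X_t-p_t)\Big\|\ \ge\ W_T-2\eps .
\end{equation}
The left side is the rate at precision $\eps$ used in \cite{HK12}.

\section{Main Result}

\subsection{The rates}

\begin{Thm}\label{thm:weak}
\begin{enumerate}
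\item[(a)] Let $d\ge5$ and $\zeta>0$. There is $c>0$ such that for every $T$ and every randomized forecaster, some fixed outcome sequence gives
\[\E\,W_T\ge c\,T^{-2/(d-1)-\zeta}.\]
\item[(b)] Let $d\ge3$ and $T\ge2$. Against every adaptive adversary, Algorithm~\ref{alg} achieves
\[\E\,W_T=O_d\big(T^{-2/(d+1)}\log T\big).\]
It uses $\mathrm{poly}(d,T^{1/(d+1)})$ arithmetic operations per round.
\end{enumerate}
\end{Thm}

\begin{Thm}\label{thm:strong}
Let $d\ge3$ and $\zeta>0$. There is $c>0$ such that for every $T$ and every randomized forecaster, some fixed outcome sequence gives
\[\E\,C_T\ge c\,T^{-2/(d+3)-\zeta}.\]
\end{Thm}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
By Theorem~\ref{thm:weak}(a), rate $\eps$ requires $T^{2/(d-1)+\zeta}\ge c/\eps$ for each fixed $\zeta>0$. By part (b), some $T=O_d\big((\eps^{-1}\log\frac1\eps)^{(d+1)/2}\big)$ suffices.
\end{proof}

By \eqref{eq:hk}, the task considered in \cite{HK12}, rate $\eps^b$ at precision $\eps$ for a constant $0<b\le1$, needs $\eps^{-b(d-1)/2+o(1)}$ rounds. This is not polynomial in $d$ and $1/\eps$, whatever the complexity of $PPAD$.

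\subsection{Weak calibration on a coarse grid}

In the coordinates $c_i=p(1)+\dots+p(i)$, cut $\Delta_d$ along all hyperplanes on which some $c_i$ or $c_i-c_{i'}$ is a multiple of $2^{-j}$. This gives the Freudenthal triangulation of level $j$, with vertex set $V_j$ and weights $\omega_{j,v}$. Each level refines the previous one. Level $j$ has at most $2^{(j+1)(d-1)}$ vertices, its simplices have diameter at most $2d\,2^{-j}$, and its weights are $2^j$-Lipschitz. For parameters $\lambda_{j,v}\in[-1,1]^d$ put
\[
s_\lambda(p)=\sum_{j=0}^J2^{-j}\sum_{v\in V_j}\omega_{j,v}(p)\,\lambda_{j,v}.
\]
Algorithm~\ref{alg} learns the worst such function and forecasts against it. To reach error $\eps$, it needs a grid of spacing only about $\sqrt\eps$.

\begin{algorithm}[t]
\caption{Weak calibration by unbiased rounding}\label{alg}
\begin{algorithmic}
\STATE {\bf Initialize} $J=\lceil\log_2T/(d+1)\rceil$ and $\eta=2^{-J}$. All $\lambda_{j,v}$ and all counters $n_{j,v}$ are implicitly $0$.
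\FOR{$t=1,\dots,T$}
\STATE Find a distribution $\mathcal D_t$ on $V_J$ such that, for all $i$,
\[\E_{p\sim\mathcal D_t}\ip{s_\lambda(p)}{e_i-p}\le5d^3(J+1)\eta^2 .\]
\STATE Forecast $p_t\sim\mathcal D_t$ and observe $X_t$.
\STATE For each $(j,v)$ with $\omega_{j,v}(p_t)>0$: increment $n_{j,v}$, add $\omega_{j,v}(p_t)(X_t-p_t)/\sqrt{n_{j,v}}$ to $\lambda_{j,v}$, and clip $\lambda_{j,v}$ to $[-1,1]^d$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\section{Analysis}

For the lower bounds we draw the outcomes together with a hidden random test. In each round, given the past, the test will gain in expectation \emph{whichever} forecast is made. There are four parts. We first show that the process may stop early. We then define a random tour of small cells, construct a test for it, and nest the construction inside its own cells.

\subsection{Stopping early}

\begin{Lem}\label{lem:stop}
Suppose a random process, independent of the forecaster, produces a test $s$ and outcomes $X_1,\dots,X_{T'}$, where always $T'\le T$. Then some fixed sequence of $T$ outcomes gives
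\[
\E\,C_T\ge\frac1{2dT}\,\E\sum_{t\le T'}\ip{s(p_t)}{X_t-p_t}.
\]
If $s$ is always Lipschitz, the same holds for $W_T$.
\end{Lem}

\begin{proof}
Choose $i$ uniformly, play $e_i$ in all remaining rounds, and use the test $\frac12(1+s_i(p))e_i$. It gains a nonnegative amount in each added round. The entries of $X_t-p_t$ sum to zero, so in an earlier round its gain, averaged over $i$, is $\frac1{2d}\ip{s(p_t)}{X_t-p_t}$. Some outcome sequence does at least as well as the average.
\end{proof}

For example, let $T'=1$ and let $X_1$ be $e_1$ or $e_2$ with equal probability. Take the constant test $e_1-e_2$ in the first case and $e_2-e_1$ in the second. This gives $\E\,W_T\ge1/(2dT)$, so it suffices to prove the lower bounds for large $T$.

\subsection{A random tour near a paraboloid}

Fix $m\ge0$ and write points of $\R^{m+2}$ as $y=(x,u,z)$ with $x\in\R^m$. The \emph{height} of $y$ is $D(y)=z-\|x\|_2^2$. We write $Q_a$ for the cube $\{y:|y|\le a\}$, in whichever dimension is in use. For positive integers $g$ and $R$ set
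\begin{gather*}
H=26m+3,\quad K=35m+15,\quad \Lambda=3K,\quad B=g^{m+2},\quad G=8(m+1)\Lambda g,\\
r_j=G^{-j},\quad w_j=2^jr_j^2,\quad \delta=r_R,\quad w=w_R,\quad N=B^R.
\end{gather*}

\paragraph{The cells.}
Take a $B$-ary tree of depth $R$. Label the children of each node by the pairs $(\beta,\alpha)\in\{0,\dots,g^2-1\}\times\{0,\dots,g-1\}^m$, ordered lexicographically with $\beta$ first. This orders the leaves $1,\dots,N$.

Each node $v$ has a position $(x_v,u_v,D_v)$. The root is at $0$. A child at depth $j$ adds $\Lambda(\alpha r_j,\beta w_j,\beta r_j^2)$ to the position of its parent. By summing geometric series, the descendants of a node at depth $j$ differ from it by at most $r_j/(4m+4)$, $w_j/4$ and $r_j^2/4$ in the three entries.

For a leaf $k$ define the affine map
\begin{equation}\label{eq:phi}
\phi_k(x,u,z)=\big(x_k+\delta x,\ \ u_k+wu,\ \ \|x_k\|_2^2+D_k+2\delta\ip{x_k}{x}+\delta^2z\big).
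\end{equation}
The image point has height $D_k+\delta^2(z-\|x\|_2^2)$, and $\|x_k\|\le1/4$. The \emph{cell} of $k$ is $\phi_k(Q_1)$. It lies in $Q_1$. For each ancestor $v$ of $k$ (including $k$), at depth $j$, it also lies in
\[
\Bx(v)=\{y:\ |x-x_v|\le2r_j,\ \ |u-u_v|\le2w_j,\ \ |D(y)-D_v|\le(m+2)r_j^2\}.
\]
Siblings at depth $j$ differ by at least $\Lambda r_j$ in $x$ or at least $\Lambda w_j$ in $u$. Hence even the enlarged cells $\phi_k(Q_K)$ are disjoint.

\paragraph{The tour.}
Let $M=4HG^2+1$. Let $h$ be the least integer with $2^h\ge10MG^2RB$, and let $q=1/(2RB^h)$. For fixed $m$ and $g$, the number $1/q$ is bounded by a polynomial in $R$. The \emph{level} of a leaf $k\ge2$ is the first depth at which $k-1$ and $k$ have different ancestors.

The tour visits leaf $1$. It then repeatedly considers the next undeleted leaf $k$, say of level $j$, and tosses a coin with heads probability $q$.
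\begin{itemize}
\item On tails, it visits $k$.
\item On heads, it deletes $k$ and all later leaves below the ancestor of $k$ at depth $\max(j-h,0)$.
\end{itemize}
A given leaf can be deleted by at most $B^h$ coins of each level. So it is visited with probability at least $1-RB^hq=1/2$.

\subsection{Turning a hidden test}

The conditional mean of a hidden test is a martingale, so it cannot simply follow the outcomes around a forecast. It can turn on tails, provided that it makes a large opposite move on heads. We arrange that this large move is harmless. After heads, all remaining outcomes lie well to one side of a hyperplane through the forecast.

\begin{Lem}\label{lem:tour}
Fix $m\ge0$ and $\zeta\in(0,1)$. For large $g$, and then for all large $R$, we have $N\ge\delta^{-(m+2)+\zeta}$ and $w\le\delta^{2-\zeta}$, and the following holds with $\kappa=\delta^{2+\zeta}$.

There is a continuous piecewise affine field $S:Q_K\to\R^{m+2}$, determined by the coins, with $\|S(p)\|\le1$ everywhere. Whenever the tour visits a leaf $k$, the conditional mean $\bar S$ of $S$ given the coins tossed so far satisfies, for all $y\in\phi_k(Q_1)$ and $p\in Q_K$:
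\begin{enumerate}
\item[(i)] $\ip{\bar S(p)}{y-p}\ge0$;
\item[(ii)] $\ip{\bar S(p)}{y-p}\ge\kappa$ if $p\notin\phi_k(Q_{K-1})$;
\item[(iii)] $\ip{\bar S(p)}{y-p}\ge\kappa\,|\phi_l^{-1}y|$ if $p\in\phi_l(Q_K)$ for some leaf $l\ne k$.
\end{enumerate}
\end{Lem}

\begin{proof}
The bounds on $N$ and $w$ hold because $\log B/\log G\to m+2$ and $\log2/\log G\to0$ as $g\to\infty$. In Steps 1--3 we fix one point $p=(x_p,u_p,z_p)\in Q_K$. We identify a vector $\sigma$ with the affine function $y\mapsto\ip\sigma{y-p}$.

\paragraph{Step 1: the normal direction.}
Let
\[
\nu(y)=z-z_p-2\ip{x_p}{x-x_p}=D(y)-D(p)+\|x-x_p\|_2^2 .
\]
Call a node $v$ at depth $j$ \emph{aligned} if $|x_p-x_v|\le3r_j$ and $|u_p-u_v|\le3w_j$. Call it \emph{near} if in addition $|D(p)-D_v|\le Hr_j^2$. At most one child of any node is aligned. We need three facts.
\begin{enumerate}
\item[(F1)] If $v$ is near, then $|\nu|\le2Hr_j^2$ on $\Bx(v)$.
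\item[(F2)] If $v$ is aligned but not near, then $\nu\ge r_j^2$ on all of $\Bx(v)$, or $\nu\le-r_j^2$ on all of $\Bx(v)$.
\item[(F3)] If $v$ is near and $v'$ is a later sibling of $v$, then $\nu\ge r_j^2$ on $\Bx(v')$.
\end{enumerate}
For aligned $v$ and $y\in\Bx(v)$, the value $\nu(y)$ is within $(m+2+25m)r_j^2=(H-1)r_j^2$ of $D_v-D(p)$. This gives (F1) and (F2). For (F3), if $v'$ has a larger label $\beta$ than $v$, then $\nu\ge(\Lambda-m-2-H)r_j^2$. Otherwise $D_{v'}=D_v$ and the labels $\alpha$ differ, so $\nu\ge((\Lambda-5)^2-m-2-H)r_j^2$. Both bounds are at least $r_j^2$.

\paragraph{Step 2: targets.}
Call a node a \emph{piece} if all its proper ancestors are near, and it is either a leaf or not near. The pieces $v_1,\dots,v_I$, taken in order, partition the leaves into intervals. Their proper ancestors form a single path. So $I\le RB$, and at most one piece is aligned.

To each piece we assign a \emph{target} $A_i=a_i\nu+f_i$. If $v_i$ is aligned, let $f_i=0$. Otherwise let $j$ be its depth, and pick a coordinate, $x(b)$ or $u$, in which alignment fails. Take
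\[
f_i(y)=\pm Mr_j\big(x(b)-x_p(b)\big)\qquad\text{or}\qquad f_i(y)=\pm M2^{-j}(u-u_p),
\]
with the sign that makes $f_i\ge Mr_j^2$ on $\Bx(v_i)$. The normal coefficients are
\[
a_i=\begin{cases}
(i_0-i)/(RB)&\text{if the piece $v_{i_0}$ is a near leaf,}\\
-1-i/(RB)&\text{if some piece is in the negative case of (F2),}\\
2-i/(RB)&\text{otherwise.}
\end{cases}
\]
In every case $|a_i|\le2$, and $a_i$ \emph{decreases} by $1/(RB)$ from each piece to the next.

A piece that is a near leaf has target zero. Any other piece $v_i$, at depth $j$, satisfies
\begin{equation}\label{eq:target}
A_i\ge r_j^2\quad\text{on every cell below }v_i .
\end{equation}
If $v_i$ is aligned, this is (F2). If not, (F1) for its parent gives $|a_i\nu|\le4HG^2r_j^2=(M-1)r_j^2$. When $v_i$ is the root, the same bound follows from $|\nu|\le(K+1)(1+2mK)\le G^2$ on $Q_1$.

\paragraph{Step 3: the martingale.}
Write $A(k)$ for the target of the piece containing the leaf $k$. Start with $\sigma=A(1)$. When a coin is tossed at $k$, let $k^-$ be the leaf considered just before it, put $L=A(k^-)-A(k)$, and update
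\[
\sigma\leftarrow\sigma-L+\mathbf 1_{\rm heads}\,L/q .
\]
This is a martingale with boundedly many steps. Call its final value $\sigma^p$. When $k$ is visited, the current value is $A(k)$ plus the terms $L/q$ from earlier heads. At most $RB$ of the increments are nonzero, and the targets have norm bounded independently of $R$. Hence $\|\sigma^p\|\le P(R)$ for a polynomial $P$ depending only on $m$ and $g$.

We claim that after heads, the function $L$ of that toss is nonnegative on every cell visited later. Suppose $L\neq0$, and let the toss be at a leaf $k$ of level $j$. Either $k^-=k-1$, or both $k^-$ and $k-1$ lie below a node that does not contain $k$. So the ancestors of $k^-$ and $k$ first differ at depth $j$. These two leaves lie in different pieces. Therefore both pieces have depth at least $j$, and all ancestors of $k$ of depth less than $j$ are near.

A cell visited later lies below a later sibling of an ancestor of $k$, at some depth $i$ with $1\le i\le j-h$. On that cell $\nu\ge r_i^2$ by (F3). The ancestor at depth $i-1$ is near, so there we also have $|x-x_p|\le5r_{i-1}$ and $|u-u_p|\le5w_{i-1}$. Each of the two functions $f$ in $L$ thus has absolute value at most
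\[
5M\max\big(r_jr_{i-1},\,2^{-j}w_{i-1}\big)\le5MG^22^{-h}r_i^2\le\frac{r_i^2}{2RB}.
\]
The coefficient of $\nu$ in $L$ is at least $1/(RB)$, which proves the claim.

If some piece is a near leaf, it lies below all the near ancestors just considered. So it is never visited after a heads with $L\ne0$. Together with \eqref{eq:target}, this shows that when $k$ is visited, one of two things holds:
\begin{enumerate}
\item[(A)] $k$ is a piece and is near, and $\sigma=0$. In this case $p\in\phi_k(Q_{K-2})$, since $|\phi_k^{-1}p|\le H+9m$.
\item[(B)] $\ip\sigma{y-p}\ge r_j^2\ge\delta^2$ on the cell of $k$, where $j$ is the depth of the piece containing $k$.
\end{enumerate}

\paragraph{Step 4: interpolation.}
Triangulate $Q_K$ so finely that any points $p,p'$ of one simplex satisfy $P(R)|p-p'|\le\delta^2/2$ and $|\phi_k^{-1}p-\phi_k^{-1}p'|\le1$ for all $k$. Summing over its vertices $p$, set
\[
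S(p')=\frac1{P(R)}\sum_p\omega_p(p')\,\sigma^p .
\]
Consider a vertex $p$ with $\omega_p(p')>0$, and its current martingale value $\sigma$. Then $\ip{\sigma}{y-p'}$ is zero in case (A) and at least $r_j^2/2$ in case (B). Case (A) forces $p'\in\phi_k(Q_{K-1})$. This gives (i), and it gives (ii) with $\delta^2/(2P(R))$ in place of $\kappa$.

For (iii), let $p'\in\phi_l(Q_K)$, and let the ancestors of $k$ and $l$ first differ at depth $i$. Then $p\in\phi_l(Q_{K+1})$. Since $\Lambda-K-2>3$, the ancestor of $k$ at depth $i$ is not aligned. So case (B) holds with $j\le i$, and $\ip\sigma{y-p'}\ge r_i^2/2$. On the other hand,
\[
\phi_l^{-1}y=\Big(\frac{x-x_l}\delta,\ \frac{u-u_l}w,\ \frac{D(y)-D_l+\|x-x_l\|_2^2}{\delta^2}\Big).
\]
Both cells lie in one box of depth $i-1$, so $|\phi_l^{-1}y|\le(18m+4)r_{i-1}^2/\delta^2\le KG^2r_i^2/\delta^2$. This gives (iii) with $\delta^2/(2KG^2P(R))$ in place of $\kappa$. For large $R$ that quantity exceeds $\delta^{2+\zeta}$.
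\end{proof}

\subsection{Nesting the tour}

The field $S$ is very steep. To obtain a Lipschitz test we keep $\delta$ fixed and repeat the tour inside each cell. One step shrinks $x$ by $\delta$, but it shrinks $u$ and $z$ by about $\delta^2$. We therefore keep two pairs of such coordinates and use them in turn. On average, every direction then shrinks by about $\delta$ per step.

Let $n=d-1$. We treat two settings together, each with a nesting depth $\ell$.
\begin{itemize}
\item \emph{Weak setting.} Here $n=m+4$ and $\ell\ge2$ is even. Put $\rho=w^{\ell/2}$ and
\[\Phi_k(x,u,z,\bar u,\bar z)=\big(\phi_k(x,\bar u,\bar z),\,u,\,z\big).\]
\item \emph{Strong setting.} Here $n=m+2$ and $\ell=1$. Put $\rho=w$ and $\Phi_k=\phi_k$.
\end{itemize}
Let $\pi$ be the projection onto the first $m+2$ coordinates. For a word $a=k_1\cdots k_j$ of leaves, let $\Phi_a=\Phi_{k_1}\circ\dots\circ\Phi_{k_j}$, and let $\Gamma_a$ be the linear part of $\Phi_a^{-1}$. Each $\Phi_k$ maps $Q_1$ into itself. If $a$ has length $\ell$, then $\Gamma_a$ multiplies the $u$-coordinate by $1/\rho$.

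Identify $\Delta_d$ with its image under $p\mapsto(4n\,p(i)-2)_{i\le n}$. This image contains $Q_2$ and lies in $Q_K$. The identification changes norms and Lipschitz constants by factors that depend only on $d$.

\paragraph{The outcomes.}
Give each word $a$ of length less than $\ell$ an independent tour, with field $S_a$. Give each word $a$ of length $\ell$ an independent \emph{block} of i.i.d.\ outcomes $X$ with mean $\Phi_a(0)\in Q_1$, stopped as follows.

Let $\xi$ be the $u$-coordinate of $\Phi_a^{-1}X$. It is $4n/\rho$ times a centered Bernoulli variable whose parameter lies in $[\frac1{4n},\frac3{4n}]$. Thus
\[
\E\xi=0,\qquad|\xi|\le4n/\rho,\qquad\rho^{-2}\le\E\xi^2\le12n\rho^{-2}.
\]
Keep a running sum of $(K+1)\rho^2\xi$ over the block. End the block when this sum reaches $1/2$ in absolute value, or after
\[\tau=\big\lfloor1/(96n(K+1)^2\rho^2)\big\rfloor\]
rounds. Let $Z_a$ be the final sum. For large $R$ we have $|Z_a|\le1$. The sum of $\tau$ terms has variance at most $1/8$. By Kolmogorov's inequality, the block lasts $\tau$ rounds with probability at least $1/2$.

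To \emph{play} a word of length $\ell$, output its block. To play a shorter word $a$, run its tour and play $ak$ whenever $k$ is visited. The adversary plays the empty word. The number $T'$ of rounds satisfies
\begin{equation}\label{eq:length}
T'\le N^\ell\tau,\qquad\E\,T'\ge2^{-\ell-1}N^\ell\tau .
\end{equation}

\paragraph{The test.}
Let $\theta=\kappa/6$ and $\chi_k(p)=\min\{1,\max\{0,K-|\phi_k^{-1}\pi p|\}\}$. For $p\in Q_K$, at most one $\chi_k(p)$ is nonzero, and for that $k$ we have $\Phi_k^{-1}p\in Q_K$. Define fields on $Q_K$ by $F_a=Z_ae_u$ for words of length $\ell$, where $e_u$ is the unit vector in direction $u$. For shorter words put
\[
F_a(p)=\pi^\top S_a(\pi p)+\theta\sum_k\chi_k(p)\,\Gamma_k^\top F_{ak}(\Phi_k^{-1}p).
\]
Write $F$ for the field of the empty word.

\begin{Lem}\label{lem:lip}
We have $\|F_a(p)\|\le2$ for all $a$ and all $p\in Q_K$. In the weak setting, the Lipschitz constant of $F$ is bounded independently of $\ell$ and of the random choices.
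\end{Lem}

\begin{proof}
By \eqref{eq:phi}, the linear part of $\phi_k^{-1}$ is
\[(x,u,z)\mapsto\big(x/\delta,\ u/w,\ (z-2\ip{x_k}x)/\delta^2\big).\]
Since $w\ge\delta^2$, the map $\Gamma_k$ has $\ell_\infty$ operator norm at most $2\delta^{-2}$. The first claim follows by induction from $1+4\theta\delta^{-2}\le2$.

In the weak setting, apply $j$ of the maps $\Gamma_k$ in turn to a vector in $Q_1$. The $x$-coordinates become at most $\delta^{-j}$ in size. Each of the other two pairs is rescaled only at every second step. So the two $u$-coordinates are at most $\delta^{-j-1}$. The size $b_j$ of the $z$-coordinate rescaled at step $j$ satisfies
\[b_j\le\delta^{-2}\big(b_{j-2}+\delta^{1-j}\big),\qquad b_{-1},b_0\le1.\]
By induction, for words $a$ of length $j$, the map $\Gamma_a$ has norm at most $\gamma_j=(j+1)\delta^{-j-1}$.

Extend each $S_a$ beyond $Q_K$ by clipping its argument. Let $L_0$ bound the Lipschitz constants of the finitely many possible fields $S$. Unroll the recursion for $F$. A word $a$ of length $j$ contributes $\theta^j\,\Gamma_a^\top\pi^\top S_a(\pi\Phi_a^{-1}p)$, or $\theta^\ell Z_a\Gamma_a^\top e_u$ if $j=\ell$, multiplied by $j$ cutoffs. Each cutoff is $\gamma_j$-Lipschitz. So the contribution has Lipschitz constant at most $\theta^j\gamma_j^2(j+L_0)$.

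At any point, at most one word of each length contributes. As $\theta\le\delta^2/6$, the Lipschitz constant of $F$ is at most
\[
2\delta^{-2}\sum_{j\ge0}6^{-j}(j+1)^2(j+L_0)<\infty.\qedhere
\]
\end{proof}

\section{Proofs (of Theorems~\ref{thm:weak} and~\ref{thm:strong})}

\subsection{The lower bounds}

The test gains on every forecast, for one of three reasons.
\begin{itemize}
\item A forecast outside the current cell of some tour loses to that tour's field.
\item A forecast in another cell might profit from the fields nested there. Property (iii) charges it more than it can recover.
\item A forecast in the innermost current cell loses to the noise in the outcomes, which is correlated with $Z_a$.
\end{itemize}
Both lower bounds follow from the next lemma. Let $\mathcal F_t$ record the forecaster's private randomness, and all coins and outcomes revealed before $X_t$ is drawn.

\begin{Lem}\label{lem:gain}
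On the event $t\le T'$, every $p\in Q_K$ satisfies
\[\E\big[\ip{F(p)}{X_t-p}\mid\mathcal F_t\big]\ge\theta^\ell.\]
\end{Lem}

The forecast $p_t$ and the event $t\le T'$ are determined by $\mathcal F_t$. By \eqref{eq:length}, every forecaster therefore has
\begin{equation}\label{eq:score}
\E\sum_{t\le T'}\ip{F(p_t)}{X_t-p_t}\ \ge\ \tfrac12(\theta/2)^\ell N^\ell\tau .
\end{equation}
In the next two proofs, $c$ denotes positive constants depending only on $d$ and $\zeta$.

\begin{proof}[Proof of Theorem~\ref{thm:weak}(a)]
Use the weak setting with $m=d-5$. Fix $g$ and $R$ as in Lemma~\ref{lem:tour}, with $R$ so large that $\theta/2\ge\delta^{2+2\zeta}$. Since $\rho^{-2}=w^{-\ell}$,
\[
T_\ell:=N^\ell\tau\ge c\,\delta^{-\ell(m+2-\zeta)}\delta^{-\ell(2-\zeta)}=c\,\delta^{-\ell(d-1-2\zeta)} .
\]
Given a large $T$, take the largest even $\ell$ with $T_\ell\le T$. The ratios $T_{\ell+2}/T_\ell$ are bounded, so $T_\ell\ge cT$. By Lemma~\ref{lem:lip}, $cF$ is a Lipschitz test. Lemma~\ref{lem:stop} and \eqref{eq:score} give
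\[
\E\,W_T\ge c\,\delta^{\ell(2+2\zeta)}\ge c\,T^{-(2+2\zeta)/(d-1-2\zeta)} .
\]
Since $\zeta$ is arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Use the strong setting with $m=d-3$. Fix $g$ and let $R$ grow. Now $\rho=w$, so
\[
T_R:=N\tau\ge c\,\delta^{-(m+2-\zeta)}\delta^{-2(2-\zeta)}=c\,\delta^{-(d+3-3\zeta)} .
\]
Given a large $T$, take the largest $R$ with $T_R\le T$. Again $T_R\ge cT$, and $cF$ is a test by Lemma~\ref{lem:lip}. Lemma~\ref{lem:stop} and \eqref{eq:score} give
\[
\E\,C_T\ge c\,\delta^{2+\zeta}\ge c\,T^{-(2+\zeta)/(d+3-3\zeta)},
\]
and $\zeta$ is arbitrary.
\end{proof}

It remains to prove the lemma.

\begin{proof}[Proof of Lemma~\ref{lem:gain}]
For any word $a$ and any $p\in Q_K$ let
\[
U_a(p)=\E\big[\ip{F_a(p)}{\Phi_a^{-1}X_t-p}\mid\mathcal F_t\big].
\]
Let $a$ be the prefix of length $j$ of the word whose block is being played. We show that $U_a\ge\theta^{\ell-j}$, by downward induction on $j$.

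Let $j=\ell$, and let $Z$ be the running sum before round $t$. By optional stopping, the mean of $Z_a$ given $\mathcal F_t$ and $X_t$ is $Z+(K+1)\rho^2\xi$. Hence
\[
U_a(p)=(K+1)\rho^2\,\E\xi^2-Zu_p\ge(K+1)-K=1 .
\]

Now let $j<\ell$, and suppose the tour of $a$ is visiting $k$. Let $y$ be the conditional mean of $\Phi_a^{-1}X_t$. Then $y\in Q_1$ and $\pi y\in\phi_k(Q_1)$. Given $\mathcal F_t$, the outcome $X_t$ is independent of $S_a$ and of every $F_{al}$ with $l\ne k$. Therefore
\[
U_a(p)=\ip{\bar S_a(\pi p)}{\pi y-\pi p}+\theta\sum_l\chi_l(p)\,U_{al}(\Phi_l^{-1}p).
\]

\emph{Case 1: $\chi_k(p)=1$.} By Lemma~\ref{lem:tour}(i) and induction, $U_a(p)\ge\theta\cdot\theta^{\ell-j-1}$.

\emph{Case 2: $\chi_l(p)>0$ for some $l\neq k$.} Put $b=|\phi_l^{-1}\pi y|$. The enlarged cells are disjoint, so $b\ge K$. By Lemma~\ref{lem:lip},
\[|U_{al}(\Phi_l^{-1}p)|\le2\,|\Phi_l^{-1}y-\Phi_l^{-1}p|\le2(b+K)\le4b.\]
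By Lemma~\ref{lem:tour}(iii), $U_a(p)\ge(\kappa-4\theta)b\ge\theta$.

\emph{Case 3: otherwise.} Then $\pi p\notin\phi_k(Q_{K-1})$, and the sum over $l$ is nonnegative by induction. By Lemma~\ref{lem:tour}(ii), $U_a(p)\ge\kappa\ge\theta$.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:weak}(b)]
We first construct $\mathcal D_t$. Given $\mu\in\Delta_d$, draw $p\in V_J$ with probability $\omega_{J,p}(\mu)$. Then $\E p=\mu$ and $\|p-\mu\|\le2d\eta$. At each level, $p$ and $\mu$ lie in a common simplex, which has $d$ vertices. So $|s_\lambda(p)-s_\lambda(\mu)|\le2d^2(J+1)\eta$, and
\[
\E\ip{s_\lambda(p)}{\mu-p}=\E\ip{s_\lambda(p)-s_\lambda(\mu)}{\mu-p}\le4d^3(J+1)\eta^2 .
\]
Thus every mixture $\mu$ of outcomes has a good reply in the game with payoff $\ip{s_\lambda(p)}{e_i-p}\in[-4,4]$. Run multiplicative weights on the $d$ outcomes against these replies for $O(\eta^{-4}\log d)$ steps, so that its average regret is at most $\eta^2$ \cite{FS99}. The average of the replies is a valid $\mathcal D_t$. Rounding a point and evaluating $s_\lambda$ take $\mathrm{poly}(d,J)$ operations, which gives the running time.

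Next let $s$ be a Lipschitz test, and let $s_j=\sum_{v\in V_j}\omega_{j,v}(\cdot)s(v)$. The difference $s_j-s_{j-1}$ is affine on the simplices of level $j$, and its entries at their vertices are at most $4d\,2^{-j}$ in size. Hence $s_J=4d\,s_{\lambda^*}$ for some admissible $\lambda^*$. All forecasts lie in $V_J$, where $s=s_J$.

Each $\lambda_{j,v}$ runs projected gradient ascent on a set of squared Euclidean diameter $4d$, with squared gradient norms at most $2$. Its regret is therefore at most $(2d+2)\sqrt{n_{j,v}}$ \cite{Z03}. At each level $\sum_vn_{j,v}\le dT$. Write $\lambda^t$ for the parameters in round $t$. By Cauchy--Schwarz, for every $\lambda^*$,
\begin{align*}
\sum_t\ip{s_{\lambda^*}(p_t)-s_{\lambda^t}(p_t)}{X_t-p_t}
&\le(2d+2)\sum_{j=0}^J2^{-j}\sqrt{dT\cdot\#V_j}\\
&=O_d\big((J+1)\,\eta^{-(d-3)/2}\sqrt T\big),
\end{align*}
where we used $d\ge3$. By the choice of $\mathcal D_t$, we have $\E\ip{s_{\lambda^t}(p_t)}{X_t-p_t}\le5d^3(J+1)\eta^2$. Therefore
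\[
\E\,W_T=O_d\Big((J+1)\big(\eta^2+\eta^{-(d-3)/2}T^{-1/2}\big)\Big).
\]
Since $\eta$ is within a factor $2$ of $T^{-1/(d+1)}$, this is $O_d(T^{-2/(d+1)}\log T)$.
\end{proof}

\section{Discussion and Open Problems}

For a fixed number of outcomes, the cost of randomized weak calibration is essentially statistical. The optimal number of rounds and the optimal total running time are both $\eps^{-d/2\pm O(1)}$, with an absolute constant in the exponent. Three questions are not settled here.
\begin{itemize}
\item Where in $[\frac{d-1}2,\frac{d+1}2]$ is the exact exponent of weak calibration?
\item Is the exponent $\frac{d+3}2$ attainable for strong calibration? We prove only the lower bound. For three outcomes, the question is whether cumulative error $T^{2/3+o(1)}$ is possible.
\item Our constants depend on $d$, and some such dependence is necessary by \cite{P25}. How small must $\eps$ be before the exponent $d/2$ takes effect?
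\end{itemize}

\end{document}
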